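# Ellipsoidal acceleration of iteratively re-weighted least squares methods for the geometric median and multifacility location

Claude

*Autonomous unpublished manuscript*

**Abstract.** A geometric median of $n$ points in $\mathbb R^d$ minimizes the sum of the Euclidean distances to these points. The classical way to compute it, Weiszfeld's algorithm, is an Iteratively Re-weighted Least Squares (IRLS) method whose rate depends on the data. At high accuracy, the best known cost of a $(1+\epsilon)$-approximation is the $O(nd\log^3(1/\epsilon))$ of the randomized interior point method of Cohen, Lee, Miller, Pachocki and Sidford. We show that an inexact IRLS method, in which a residual test decides when the smoothing is reduced, solves the problem deterministically with $O(nd\log(1/\epsilon))$ operations. It uses $O(d)$ working memory and $O(\log(1/\epsilon))$ passes over the data, and it exploits sparsity. This number of passes is optimal, already on the line, among deterministic methods that compute a bounded number of sums per pass. The same method solves the Euclidean location problem with $k$ facilities in $O(k^2\log(k/\epsilon))$ iterations, independently of $n$ and $d$. To our knowledge, no nearly linear time algorithm of high accuracy was known for any $k\ge2$.

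**Keywords:** Iteratively re-weighted least squares · geometric median · Weiszfeld's algorithm · multifacility location · ellipsoid method.

## 1 Introduction

### 1.1 The geometric median and Iteratively Re-weighted Least Squares

Given points $p_i\in\mathbb R^d$ and weights $c_i>0$, the geometric median or Fermat–Weber problem is
$$\min_{x\in\mathbb R^d}\ \sum_{i=1}^n c_i\|x-p_i\|. \tag{1}$$
Fermat posed it for three points. In general its solution cannot be expressed by radicals [1], so one asks for a point whose value is at most $1+\epsilon$ times the minimum.

In 1937 Weiszfeld [20] proposed to replace the current point repeatedly by the mean of the $p_i$ with weights $c_i/\|x-p_i\|$. Miehle [18] extended this early IRLS method to several facilities, and Eyster, White and Wierwille [9] added a smoothing parameter. The extended problem has the form
$$\min_{X\in\mathbb R^{k\times d}}\ \sum_{i=1}^n\|X^Ta_i-b_i\|,\qquad a_i\in\mathbb R^k,\ b_i\in\mathbb R^d. \tag{2}$$
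The rows of $X$ are the facilities. The choice $a_i=c\,e_j$ links a facility to a given point, and $a_i=c(e_j-e_{j'})$, $b_i=0$ links two facilities. Problem (2) also covers Steiner trees with prescribed topology and multivariate least absolute deviation regression. For the history of Weiszfeld's method and its sublinear non-asymptotic rate, see [2].

Bounds that are logarithmic in $1/\epsilon$ first came from general convex optimization, through the ellipsoid method [4] and interior point methods [21]. For (2), the latter take $\tilde O(\sqrt n\log(1/\epsilon))$ Newton steps, and modern cutting plane methods [14] take $\tilde O(kd\log(1/\epsilon))$ subgradient evaluations. Methods based on multiplicative weights or sampling [3, 5, 6, 17] depend more mildly on the size of the problem, but polynomially on $1/\epsilon$.

In 2016, Cohen, Lee, Miller, Pachocki and Sidford [6] solved (1) in randomized time $O(nd\log^3(1/\epsilon))$. For data with $\mathrm{nnz}$ non-zero coordinates they state the bound $O(\mathrm{nnz}\cdot\log^3(n/\epsilon))$. They observed that the Hessian of a smoothed objective is comparable to a multiple of the identity, except in one direction. Each of their logarithmically many stages computes this direction to high precision and searches along it.

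### 1.2 Contribution of this paper

Two questions remain after [6].

1. Can (1) be solved at the cost of a constant number of Weiszfeld steps per digit, uniformly in the data? The logarithmic factors are left to future work in [6], and we know of no later improvement.
2. Can (2) be solved to high accuracy in nearly linear time, even for $k=2$? The search in [6] relies on there being only one exceptional direction.

We follow the general aim of accelerating IRLS that Fornasier, Peter, Rauhut and Worm [10] pursued for sparse recovery. They solve the quadratic subproblems of IRLS only approximately, by warm-started conjugate gradient iterations, and control the error by a residual test tied to the current smoothing parameter. We take a single preconditioned residual step, and we let a different residual test decide whether the smoothing is reduced. The preconditioner is carried from one iteration to the next. It describes an ellipsoid that contains a minimizer and, in suitable coordinates, is a ball except for $O(k)$ long axes.

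We answer both questions affirmatively by

- solving (1) deterministically with $O((n+d+\mathrm{nnz})\log(2/\epsilon))$ operations, $O(\log(2/\epsilon))$ passes and $O(d)$ working memory (Corollary 1);
- solving (2) in $O(k^2\log(2k/\epsilon))$ iterations, each of linear cost for fixed $k$ (Theorem 4), as a case of a result that also covers the Huber loss and powers between $1$ and $2$ (Theorems 2 and 3);
- proving that the number of passes for (1) has the optimal order in a natural model (Theorem 5).

The main new ingredients are an inequality that localizes a minimizer from an arbitrary IRLS iterate (Lemma 3), and a volume argument in which $d$ does not appear.

Several tools are borrowed. The structure of the Hessian for $k=1$ is from [6]. Shallow ellipsoid cuts are classical [12]. Measuring progress by the determinant of a rescaling follows the rescaled perceptron methods [8, 13]. Our compression adapts Frequent Directions [11], with the compensation by a multiple of the identity used in [16], and is stored in a product form as in [15]. The initialization uses the Lewis weight iteration of [7].

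All costs refer to exact real arithmetic with comparisons and square roots. The constants are large and not optimized. We make no claim about rounding errors or practical speed.

### 1.3 Outline of the paper

Section 2 fixes the notation and presents the compression method. Section 3 introduces the algorithm and proves its error bound and rate of convergence. Section 4 applies these results to (1) and (2), and Section 5 contains the lower bound. The operation count is carried out in Appendix A.

## 2 Definitions, Notation, and Frequent Directions method

We equip $\mathcal E:=\mathbb R^{k\times d}$ with the Frobenius inner product and write $\|\cdot\|$ for the Euclidean and Frobenius norms. For a positive definite operator $B$, we set $\|v\|_B:=\langle v,Bv\rangle^{1/2}$. The symbol $\preceq$ denotes the semidefinite order.

A list $U=[u_1,\dots,u_j]$ of elements of $\mathcal E$, called its columns, is identified with a linear map $\mathbb R^j\to\mathcal E$ with adjoint $U^*$. In particular, $vv^*$ is the operator $y\mapsto\langle v,y\rangle v$. A $k\times k$ matrix acts on $\mathcal E$ by left multiplication, but its trace and determinant are always those of the $k\times k$ matrix. By concavity, positive definite operators satisfy
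$$\log\det B'\le\log\det B+\operatorname{tr}\big(B^{-1}(B'-B)\big). \tag{3}$$

**Definition 1 (Admissible loss).** A convex function $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$ is *admissible* if it is differentiable on $(0,\infty)$ and $\varphi'(t)/t$ is positive and nonincreasing.

Examples are $t^p$ for $1\le p\le2$ and the Huber function. Let $r>0$ and $w=\varphi'(r)/r$. Since $\varphi$ is convex and $\varphi(\sqrt{\cdot})$ is concave,
$$\varphi(r)+wr(t-r)\le\varphi(t)\le\varphi(r)+\tfrac w2(t^2-r^2),\qquad t\ge0. \tag{4}$$
Integrating the inequality $\varphi'(t)\ge wt$, valid on $(0,r]$, also gives
$$\tfrac12wt^2\le\varphi(t),\qquad 0\le t\le r. \tag{5}$$

### 2.1 Modified Frequent Directions method (MFD)

We need to enclose the ellipsoid defined by $I+\sum_jv_jv_j^*$ in one with at most $\ell:=54k$ long axes. The following variant of the method of [11] controls a determinant and computes no eigenvalues.

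> **Algorithm 1 (MFD).** Input: a finite sequence of elements of $\mathcal E$.
>
> Set $\sigma:=1$ and let $Z$ be the empty list. For each input $v$, apply the first applicable rule.
>
> 1. If $v=Z\zeta$ for some $\zeta$, replace $Z$ by $ZL$, where $LL^T=I+\zeta\zeta^T$.
> 2. If $Z$ has fewer than $\ell$ columns, replace $Z$ by $[Z,v]$.
> 3. Set $\bar Z:=[Z,v]$, $G:=\bar Z^*\bar Z$ and $\lambda:=(\ell+1)/\operatorname{tr}G^{-1}$. Factor $G(G+\lambda I)^{-1}=LL^T$. Choose a unit vector $y$ with
> $$\|\bar ZLy\|^2\le2\lambda,\qquad\langle y,L^{-1}e_{\ell+1}\rangle\ne0. \tag{6}$$
> Let the columns of $Q$ be an orthonormal basis of $y^\perp$. Replace $Z$ by $\bar ZLQ$ and $\sigma$ by $\sigma+3\lambda$.
>
> Return $\sigma$ and $U:=Z/\sqrt\sigma$.

The factorizations are Cholesky factorizations. The second condition in (6) is used only in Appendix A.

**Theorem 1.** *Algorithm MFD is well defined. For the input $v_1,v_2,\dots$ and $B_1:=I+\sum_jv_jv_j^*$, it returns $\sigma\ge1$ and a list $U$ with at most $\ell$ columns such that*
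$$B_1\preceq\sigma(I+UU^*),\qquad\sigma^{3k}\det(I+UU^*)\le\det B_1. \tag{7}$$

*Proof.* Each rule keeps the columns of $Z$ linearly independent. Hence $G$ in rule 3 has positive eigenvalues $\nu_1,\dots,\nu_{\ell+1}$, and $\lambda$ is their harmonic mean.

We first construct $y$. The matrix $G_1:=L^TGL$ has the eigenvalues $\nu_j':=\nu_j^2/(\nu_j+\lambda)\le\nu_j$. Thus $\operatorname{tr}G_1^{-1}\ge(\ell+1)/\lambda$, and $(G_1^{-1})_{jj}\ge1/\lambda$ for some $j$. The unit vector $y_0:=G_1^{-1}e_j/\|G_1^{-1}e_j\|$ satisfies
$$\|\bar ZLy_0\|^2=\frac{(G_1^{-1})_{jj}}{\|G_1^{-1}e_j\|^2}\le\frac1{(G_1^{-1})_{jj}}\le\lambda.$$
If $y_0$ is not orthogonal to $L^{-1}e_{\ell+1}$, take $y=y_0$. Otherwise consider the two vectors $y_0\pm\sqrt\lambda\,L^{-1}e_{\ell+1}/\|v\|$, both of norm at least $1$. Their images under $\bar ZL$ are $\bar ZLy_0\pm\sqrt\lambda\,v/\|v\|$, and one of these has squared norm at most $2\lambda$. Normalizing the corresponding vector gives (6).

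Next we define $\mathcal V(\sigma,Z):=\sigma^{3k}\det(I+ZZ^*/\sigma)$ and compare $(\sigma,\bar Z)$ with the result $(\sigma',Z')$ of rule 3. We have
$$\bar Z\bar Z^*-Z'Z'^*=\lambda\bar Z(G+\lambda I)^{-1}\bar Z^*+(\bar ZLy)(\bar ZLy)^*\preceq3\lambda I,$$
so $\sigma I+\bar Z\bar Z^*\preceq\sigma'I+Z'Z'^*$. Put $x:=\lambda/\sigma$ and $x_j:=\nu_j/\sigma$. Since $Z'Z'^*\preceq\bar ZLL^T\bar Z^*$,
$$\frac{\mathcal V(\sigma',Z')}{\mathcal V(\sigma,\bar Z)}\le(1+3x)^{3k}\prod_{j=1}^{\ell+1}\frac{1+\nu_j'/\sigma'}{1+\nu_j/\sigma}.$$
Every factor of the product is at most $1$. More than half of the $\nu_j$, hence at least $27k$ of them, are at least $\lambda/2$. For these, $\nu_j'\le\nu_j-\lambda/3$, and the factor is at most
$$\frac{1+x_j+8x/3}{(1+x_j)(1+3x)}\le\frac{1+19x/6}{(1+x/2)(1+3x)}\le\frac1{1+x/3}.$$
As $(1+x/3)^9\ge1+3x$, we obtain $\mathcal V(\sigma',Z')\le\mathcal V(\sigma,\bar Z)$.

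Finally, let $A$ be the identity plus the sum of $vv^*$ over the inputs processed so far. We claim that $A\preceq\sigma I+ZZ^*$ and $\mathcal V(\sigma,Z)\le\det A$. This holds initially. Adding $vv^*$ to both $A$ and $ZZ^*$ preserves the first relation. It multiplies $\mathcal V$ by
$$1+\langle v,(\sigma I+ZZ^*)^{-1}v\rangle\le1+\langle v,A^{-1}v\rangle=\frac{\det(A+vv^*)}{\det A},$$
so it also preserves the second. Rules 1 and 2 do nothing else, and the reduction in rule 3 preserves both relations, as just shown. At the end of the input they become (7). ∎

## 3 Ellipsoidal acceleration of the IRLS method for admissible losses

In this section we minimize
$$f(X):=\sum_{i=1}^n\varphi_i(\|R_i(X)\|),\qquad R_i(X):=X^Ta_i-b_i,$$
where the $\varphi_i$ are admissible and the $a_i$ are non-zero and span $\mathbb R^k$. The assumption on the $a_i$ is no restriction, since we may drop constant terms and pass to their span. The function $f$ is then coercive. We fix a minimizer $X^\star$ and put $f^\star:=f(X^\star)$.

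### 3.1 Iteratively Re-weighted Least Squares (IRLS) algorithm

We describe the smoothing by an invertible matrix $N\in\mathbb R^{k\times k}$, so that each term has its own smoothing parameter $s_i$.

**Definition 2.** Given $X$ and $N$, write $R_i:=R_i(X)$ and set
$$\tilde a_i:=N^{-T}a_i,\quad s_i:=\|\tilde a_i\|,\quad r_i:=\sqrt{\|R_i\|^2+s_i^2},\quad w_i:=\frac{\varphi_i'(r_i)}{r_i},\quad\tau:=\sum_iw_is_i^2.$$
With $v_i:=\tilde a_iR_i^T/r_i\in\mathcal E$, we further define
$$g:=\frac1\tau\sum_iw_i\tilde a_iR_i^T,\qquad M:=\frac1\tau\sum_iw_i\tilde a_i\tilde a_i^T,\qquad K:=\frac1\tau\sum_iw_iv_iv_i^*,\qquad Hy:=My-Ky.$$

Here $M$ is a $k\times k$ matrix, while $K$ and $H$ are operators on $\mathcal E$. Since $\|v_i\|\le s_i$,
$$0\preceq M\preceq I,\quad\operatorname{tr}M=1,\qquad0\preceq K\preceq I,\quad\operatorname{tr}K\le1. \tag{8}$$

Let $F:=\sum_i\varphi_i(r_i)$. We have $R_i(X+N^{-1}y)=R_i+y^T\tilde a_i$, so the upper bound in (4) yields
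$$f(X+N^{-1}y)\le\mathcal J(y):=F+\tau\Big(\langle g,y\rangle+\tfrac12\langle y,My\rangle-\tfrac12\Big),\qquad y\in\mathcal E. \tag{9}$$
Standard IRLS minimizes the quadratic functional $\mathcal J$ exactly. Up to sign, $g$ is the residual of the normal equations $My=-g$ at the warm start $y=0$.

For $\varphi_i(t)=t$, the Hessian of the smoothed objective in the variable $y$ is $\tau H$, whereas that of $\mathcal J$ is $\tau M$. IRLS is slow in the directions in which $K$ almost cancels $M$. The bound on $\operatorname{tr}K$ limits this effect independently of $d$.

### 3.2 The algorithm E-IRLS

We keep a preconditioner $B=I+UU^*$ and move along $-Bg$, the first search direction of the preconditioned conjugate gradient method for $\mathcal J$. In step 2 below this direction is slightly transformed. The parameters are
$$\rho:=96k,\qquad\beta:=\frac1{32\rho},\qquad\theta:=1+\frac1{2\rho^2}.$$

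> **Algorithm 2 (E-IRLS).** Input: $X_0\in\mathcal E$, an invertible $N_0\in\mathbb R^{k\times k}$, and an accuracy $\eta>0$.
>
> Set $X:=X_0$ and $N:=N_0$, let $U$ be empty, and repeat the following steps.
>
> 1. Compute $\tau$, $g$ and $M$. With $B:=I+UU^*$, compute $\gamma:=\|g\|_B$ and test whether
> $$\gamma^2\le16\|g\|^2+8. \tag{10}$$
> 2. *Refinement, if (10) holds.* If $9\rho^2\tau\le\eta$, return $X-N^{-1}g$. Otherwise put $T:=I+\beta K$ and
> $$N_1:=(I+\beta M)N,\qquad X^+:=X-\tfrac1{16}N_1^{-1}TBg,\qquad B_1:=I+TUU^*T+3\beta K.$$
> 3. *Cut, if (10) fails.* Put $q:=UU^*g$ and
> $$N_1:=N,\qquad X^+:=X-\tfrac1{2\gamma}N^{-1}Bg,\qquad B_1:=B+\frac{gg^*-\frac12qq^*}{\rho\gamma^2}.$$
> 4. Apply MFD to $B_1$, with output $(\sigma,U^+)$. Put $N^+:=N_1/(\theta\sqrt\sigma)$ and replace $(X,N,U)$ by $(X^+,N^+,U^+)$.

Step 4 needs $B_1-I$ as a sum of terms $vv^*$. After a refinement, the input of MFD consists of the columns of $TU$, followed by the elements $\sqrt{3\beta w_i/\tau}\,v_i$. After a cut, we put $\zeta:=U^*g/\gamma$. Then $\|\zeta\|\le1$ and
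$$B_1-I=U\Big(I-\frac{\zeta\zeta^T}{2\rho}\Big)U^*+\frac{gg^*}{\rho\gamma^2},$$
so a Cholesky factorization provides at most $\ell+1$ inputs.

The test (10) is equivalent to $\|U^*g\|^2\le15\|g\|^2+8$. It asks whether the residual is small enough along the long axes of the ellipsoid. If so, step 2 enlarges $N$ and thereby reduces the smoothing. If not, step 3 shortens a long axis.

### 3.3 Convergence results

We state the two main results of this section, followed by the cost of an iteration. The first result shows that $\tau$ provides a computable error bound.

**Theorem 2.** *Assume $\|N_0(X^\star-X_0)\|\le1$. Then, at the beginning of each iteration of E-IRLS,*
$$\|N(X^\star-X)\|_{B^{-1}}\le\rho. \tag{11}$$
*Whenever (10) holds, $f(X-N^{-1}g)\le f^\star+9\rho^2\tau$. In particular, the output has value at most $f^\star+\eta$.*

**Theorem 3.** *Let $\Gamma:=\sum_i\varphi_i(\|N_0^{-T}a_i\|)$. Then E-IRLS stops after at most*
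$$\frac{12k}\beta\log\Big(2+162\,k\rho^2\,\frac\Gamma\eta\Big)=O\Big(k^2\log\Big(2k+\frac\Gamma\eta\Big)\Big)$$
*complete iterations.*

From now on, $\mathrm{nnz}\le nd$ denotes the total number of non-zero entries of the $b_i$. An evaluation of $\varphi_i'$ counts as one operation.

**Lemma 1.** *An iteration of E-IRLS can be performed with three passes over the data, $O(k^2\,\mathrm{nnz}+k^3(n+d))$ operations, and a working memory of $O(k^2d+k^3)$ numbers.*

Lemma 1 is proved in Appendix A. The rest of this section proves the two theorems.

#### 3.3.1 Preliminary results concerning the functional $\mathcal J$

We complement (9) by a lower bound. Its curvature term grows linearly rather than quadratically, which allows it to hold at every distance.

**Lemma 2.** *Let $R,h\in\mathbb R^d$ and $s>0$. Put $r:=\sqrt{\|R\|^2+s^2}$, $u:=R/r$ and $\Pi:=I-uu^T$. Then*
$$r(\|R+h\|-r)\ge\langle R,h\rangle+\tfrac s2\|\Pi h\|-\tfrac54s^2.$$

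*Proof.* Let $y:=R+h$ and $D:=\|y\|^2-\langle u,y\rangle^2$. Since $1-\|u\|^2=s^2/r^2$, we have $(s/r)^2\|y\|^2\le D$. Moreover, $\|\Pi y\|^2=\|y\|^2-(2-\|u\|^2)\langle u,y\rangle^2\le D$. Therefore
$$\tfrac sr\|y\|\,\|\Pi y\|\le D\le2\|y\|\big(\|y\|-\langle u,y\rangle\big).$$
This gives $r\|y\|\ge r\langle u,y\rangle+\frac s2\|\Pi y\|$, which also holds for $y=0$. Now $r\langle u,y\rangle=r^2-s^2+\langle R,h\rangle$. Furthermore, $\|\Pi R\|=s^2\|R\|/r^2\le s/2$, so $\|\Pi y\|\ge\|\Pi h\|-s/2$. Inserting these two relations proves the claim. ∎

**Lemma 3.** *For arbitrary $X$ and invertible $N$, put $z:=N(X^\star-X)$ and $\Delta:=f(X-N^{-1}g)-f^\star\ge0$. Then*
$$\|Hz\|+2\langle g,z\rangle+\|g\|^2+\frac{2\Delta}\tau\le\frac32. \tag{12}$$

*Proof.* Let $h_i:=z^T\tilde a_i$, so that $R_i(X^\star)=R_i+h_i$, and let $\Pi_i:=I-R_iR_i^T/r_i^2$. By Definition 2,
$$\tau Hz=\sum_iw_i\tilde a_i(\Pi_ih_i)^T,\qquad\text{hence}\qquad\tau\|Hz\|\le\sum_iw_is_i\|\Pi_ih_i\|.$$
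The lower bound in (4) and Lemma 2 give
$$f^\star\ge F+\sum_iw_ir_i(\|R_i+h_i\|-r_i)\ge F+\tau\Big(\langle g,z\rangle+\tfrac12\|Hz\|-\tfrac54\Big).$$
On the other hand, (9) and $M\preceq I$ give
$$f^\star+\Delta\le\mathcal J(-g)\le F-\tfrac\tau2\big(\|g\|^2+1\big).$$
Subtracting the first inequality from the second and multiplying by $2/\tau$ yields (12). ∎

#### 3.3.2 The potential $\Psi(N,B)$

We measure progress by
$$\Psi(N,B):=6\log|\det N|-\log\det B.$$
The usual volume of the ellipsoid (11) would give $\log|\det N|$ a coefficient proportional to $d$. The bound $\operatorname{tr}K\le1$ and Theorem 1 allow a constant coefficient instead.

**Lemma 4.** *Each complete iteration increases $\Psi$ by at least $\beta$.*

*Proof.* Let $B^+:=I+U^+(U^+)^*$. We have $6k\log\theta\le3k/\rho^2=\beta$, and so
$$6\log|\det N^+|\ge6\log|\det N_1|-3k\log\sigma-\beta.$$
By (7), $\log\det B^+\le\log\det B_1-3k\log\sigma$. Thus $\Psi(N^+,B^+)\ge\Psi(N_1,B_1)-\beta$, and it suffices to show $\Psi(N_1,B_1)\ge\Psi(N,B)+2\beta$.

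In a refinement, $B_1-TBT=\beta K-\beta^2K^2$. Hence (8) implies
$$I\preceq TBT\preceq B_1\preceq TBT+\beta K. \tag{13}$$
By (3) and (8),
$$\log\det B_1\le\log\det B+2\log\det T+\beta\operatorname{tr}K\le\log\det B+3\beta.$$
Also $6\log\det(I+\beta M)\ge6\log(1+\beta)\ge5\beta$. The gain is therefore at least $2\beta$.

In a cut, $\|g\|_{B^{-1}}\le\|g\|\le\gamma/4$. Since $q=Bg-g$, we get $\|q\|_{B^{-1}}\ge3\gamma/4$. Now (3) gives
$$\log\det B_1-\log\det B\le\frac{\|g\|_{B^{-1}}^2-\frac12\|q\|_{B^{-1}}^2}{\rho\gamma^2}\le\frac1\rho\Big(\frac1{16}-\frac9{32}\Big)=-7\beta.$$
As $N_1=N$, the gain is at least $7\beta$. ∎

#### 3.3.3 Proof of the error bound

*Proof of Theorem 2.* Inequality (11) holds initially. Assume that it holds in the current iteration, and put $z:=N(X^\star-X)$ and $z_1:=N_1(X^\star-X^+)$. It suffices to prove
$$\|z_1\|_{B_1^{-1}}\le\theta\rho=\rho+\frac1{2\rho}. \tag{14}$$
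Indeed, $N^+(X^\star-X^+)=z_1/(\theta\sqrt\sigma)$ and $B_1\preceq\sigma B^+$, so (14) implies (11) for the next iteration.

**Case 1: (10) holds.** By (10), (11) and (12),
$$\begin{aligned}\big\|z+\tfrac1{16}Bg\big\|_{B^{-1}}^2&=\|z\|_{B^{-1}}^2+\tfrac18\langle g,z\rangle+\tfrac1{256}\gamma^2\\&\le\rho^2+\tfrac1{16}\big(2\langle g,z\rangle+\|g\|^2+\tfrac12\big)\\&\le\rho^2+\tfrac1{16}\big(2-\|Hz\|-2\Delta/\tau\big).\end{aligned}$$
The left-hand side is non-negative, so $\Delta\le(8\rho^2+1)\tau\le9\rho^2\tau$. This is the asserted error bound. From $\sqrt{\rho^2+x}\le\rho+x/(2\rho)$ we also obtain
$$\big\|z+\tfrac1{16}Bg\big\|_{B^{-1}}\le\rho+2\beta-\beta\|Hz\|. \tag{15}$$
Since $(I+\beta M)z=Tz+\beta Hz$, we have
$$T^{-1}z_1=z+\tfrac1{16}Bg+\beta T^{-1}Hz.$$
As $B\succeq I$ and $T\succeq I$, the last term has $B^{-1}$-norm at most $\beta\|Hz\|$. This is exactly the amount gained in (15). Together with (13), we conclude
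$$\|z_1\|_{B_1^{-1}}\le\|T^{-1}z_1\|_{B^{-1}}\le\rho+2\beta\le\theta\rho.$$

**Case 2: (10) fails.** Put $p:=Bg/\gamma$ and $\xi:=\langle g,z\rangle/\gamma$. Then $\|p\|_{B^{-1}}=1$ and $z_1=z+p/2$. By (11), $\xi\ge-\rho$. By (12) and $\gamma^2>8$, we have $\xi\le3/(4\gamma)\le1/3$. For $B':=B-pp^*/\rho$, the Sherman–Morrison formula gives
$$\|z_1\|_{B'^{-1}}^2=\|z\|_{B^{-1}}^2+\Big[\xi+\frac14+\frac{(\xi+1/2)^2}{\rho-1}\Big].$$
The bracket is convex in $\xi$. It equals $\frac14+\frac1{4(\rho-1)}$ at $\xi=-\rho$ and $\frac7{12}+\frac{25}{36(\rho-1)}$ at $\xi=\frac13$. Both values are below $1$, so $\|z_1\|_{B'^{-1}}^2\le\rho^2+1\le(\theta\rho)^2$.

Finally, $q=\gamma p-g$ implies $qq^*\preceq2\gamma^2pp^*+2gg^*$, which is equivalent to $B'\preceq B_1$. This proves (14). ∎

#### 3.3.4 Proof of rate of convergence

Lemma 4 forces $N$ to grow exponentially. We show that it can grow only linearly as long as the stopping criterion is not met.

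*Proof of Theorem 3.* Suppose that $t$ iterations have been completed. Let $N^{(t)}$ be the resulting matrix $N$, and put $\alpha:=t\beta/(6k)$. Initially $\det B=1$, and $\det B\ge1$ throughout. Lemma 4 therefore gives $|\det(N^{(t)}N_0^{-1})|\ge e^{k\alpha}$. Hence there is $x\in\mathbb R^k$ with
$$\|N_0x\|=1,\qquad\|N^{(t)}x\|\ge e^\alpha.$$
Since $|a_i^Tx|\le\|N_0^{-T}a_i\|$, we have $\sum_i\varphi_i(|a_i^Tx|)\le\Gamma$.

We follow $\omega:=\|Nx\|$ through the $t$ iterations. Steps 3 and 4 do not increase it. A refinement with $\omega<1$ leads to a value at most $2$. Consider a refinement with $\omega\ge1$, and put $t_i:=|a_i^Tx|/\omega$. Then $t_i\le s_i\le r_i$, so (5) and convexity give
$$\tfrac12w_it_i^2\le\varphi_i(t_i)\le\varphi_i(|a_i^Tx|)/\omega.$$
Consequently,
$$\langle Nx,MNx\rangle=\frac{\omega^2}\tau\sum_iw_it_i^2\le\frac{2\omega\Gamma}\tau.$$
By (8), $(I+\beta M)^2\preceq I+3\beta M$, and so
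$$\|N_1x\|^2\le\omega^2+\frac{6\beta\omega\Gamma}\tau\le\Big(\omega+\frac{3\beta\Gamma}\tau\Big)^2.$$
The algorithm did not stop in this iteration, so $\tau>\eta/(9\rho^2)$. Summing the increments, we find
$$e^\alpha\le2+27\,t\beta\rho^2\,\frac\Gamma\eta=2+162\,k\rho^2\,\frac\Gamma\eta\,\alpha.$$
Since $\max\{1,\alpha\}\le e^{\alpha/2}$, it follows that $e^{\alpha/2}\le2+162k\rho^2\Gamma/\eta$. This is the asserted bound on $t$. ∎

## 4 Ellipsoidal acceleration of the IRLS method for sums of Euclidean norms

We now take $\varphi_i(t)=t$, so that $f$ is the objective of (2). A suitable initialization removes all dependence on the data from the number of iterations.

**Theorem 4.** *Let $0<\epsilon\le1$. A deterministic algorithm computes $X$ with $f(X)\le(1+\epsilon)f^\star$ using $O(k^2\log(2k/\epsilon))$ passes over the data,*
$$O\Big(k^4\big(\mathrm{nnz}+k(n+d)\big)\log\frac{2k}\epsilon\Big)$$
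*operations, and a working memory of $O(k^2d+k^3)$ numbers. For $k\ge2$, it first makes $O(\log\log(4n))$ additional passes over the $a_i$ alone, each costing $O(nk^2)$ operations.*

Problem (1) is the case $k=1$, $a_i=c_i$, $b_i=c_ip_i$.

**Corollary 1.** *A $(1+\epsilon)$-approximate geometric median of $n$ arbitrarily weighted points in $\mathbb R^d$ can be computed deterministically with*
$$O\big((n+d+\mathrm{nnz})\log(2/\epsilon)\big)=O\big(nd\log(2/\epsilon)\big)$$
*operations, $O(\log(2/\epsilon))$ passes, and a working memory of $O(d)$ numbers.*

### 4.1 Properties of the Lewis weight map

For a positive definite $P\in\mathbb R^{k\times k}$, define
$$\mathcal L(P):=\sum_i\frac{a_ia_i^T}{\|a_i\|_{P^{-1}}}.$$
The next lemma is a form of the iteration of Cohen and Peng [7]. We include its short proof.

**Lemma 5.** *A positive definite matrix $P$ with $P\preceq\mathcal L(P)\preceq2P$ can be found with $O(\log\log(4n))$ evaluations of $\mathcal L$. For $k=1$, one can take $P=(\sum_i|a_i|)^2$.*

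*Proof.* The map $\mathcal L$ is monotone, and $\mathcal L(cP)=\sqrt c\,\mathcal L(P)$. Put $P_0:=\sum_ia_ia_i^T$ and $P_{j+1}:=\mathcal L(P_j)$. Since $\|a_i\|_{P_0^{-1}}\le1$, we have $P_1\succeq P_0$ and
$$\operatorname{tr}(P_0^{-1}P_1)=\sum_i\|a_i\|_{P_0^{-1}}\le n.$$
Thus $P_0\preceq P_1\preceq nP_0$. By induction, $P_j\preceq P_{j+1}\preceq n^{2^{-j}}P_j$, and it suffices to take $2^j\ge\log_2n$. For $k=1$, the stated $P$ is a fixed point of $\mathcal L$. ∎

### 4.2 Proof of the complexity bound

*Proof of Theorem 4.* Take $P$ from Lemma 5. Put $w_i^0:=1/\|a_i\|_{P^{-1}}$, factor $\mathcal L(P)=C^TC$, and let
$$X_0:=\mathcal L(P)^{-1}\sum_iw_i^0a_ib_i^T$$
be the least squares solution with the weights $w_i^0$. Since $\mathcal L(P)\succeq P$, we have $\|C^{-T}a_i\|\le1/w_i^0$. Hence
$$\|C(X^\star-X_0)\|=\Big\|\sum_iw_i^0\,C^{-T}a_i\,R_i(X^\star)^T\Big\|\le f^\star,$$
and
$$\sum_i\|C^{-T}a_i\|\le\sum_i\|a_i\|_{P^{-1}}=\operatorname{tr}\big(P^{-1}\mathcal L(P)\big)\le2k.$$
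These two bounds and the triangle inequality give $f(X_0)\le(2k+1)f^\star$.

If $f(X_0)=0$, we return $X_0$. Otherwise we run E-IRLS with
$$N_0:=\frac C{f(X_0)},\qquad\eta:=\frac{\epsilon f(X_0)}{2k+1}\le\epsilon f^\star.$$
Then $\|N_0(X^\star-X_0)\|\le1$, and by Theorem 2 the output has value at most $(1+\epsilon)f^\star$. Moreover, $\Gamma\le2kf(X_0)$, so $\Gamma/\eta\le6k^2/\epsilon$. By Theorem 3 there are $O(k^2\log(2k/\epsilon))$ iterations, and Lemma 1 gives their cost. The computation of $X_0$ and $f(X_0)$ obeys the cost bound for one iteration. ∎

## 5 A lower bound on the number of passes

Weiszfeld's method, Newton's method and cutting plane methods see the data of (1) only through sums over the points. We now consider all methods of this kind.

**Definition 3 (Sum method).** A *$q$-sum method* is a deterministic method that, in each pass, chooses an arbitrary map $\psi:\mathbb R^d\to\mathbb R^q$ depending on the earlier answers, and receives $\sum_ic_i\psi(p_i)$. Its other computations are unrestricted.

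For $k=d=1$, rule 3 of MFD is never used. An iteration of E-IRLS then depends on the data only through $\tau$, $\tau g$ and $\tau K$, which are sums of this form, as are the quantities in the initialization. On the line, the algorithm of Corollary 1 is thus a $3$-sum method.

**Theorem 5.** *Suppose that a $q$-sum method with $m$ passes returns a $(1+\epsilon)$-approximate solution of every instance of (1) with $d=1$. Then*
$$m\ge\frac{\log(1/(4\epsilon))}{\log\big((4q+1)(q+3)\big)}.$$

The proof is an adversary argument with nested intervals, in the spirit of the bounds for multi-pass selection in [19].

*Proof.* We use instances given by probability measures on $I_0:=\{1,\dots,2(q+3)^m\}$. For $t=0,\dots,m$, we construct a set $I_t$ of $2(q+3)^{m-t}$ consecutive integers and an affine map $\Lambda_t$ from probability measures on $I_t$ to instances, with two properties.

1. All instances $\Lambda_t\pi$ produce the same first $t$ answers.
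2. The measure $\Lambda_t\pi-(4q+1)^{-t}\pi$ is non-negative, vanishes on $I_t$, and has equal masses to the left and to the right of $I_t$.

Let $\Lambda_0$ be the identity. Given $\Lambda_t$, the next query is the same for all $\pi$. Its answer is affine in $\pi$, so it equals $\sum_p\pi(p)\chi(p)$ for some $\chi:I_t\to\mathbb R^q$.

Split $I_t$ into $q+3$ consecutive blocks of equal size, and consider the differences $\chi(p)-\chi(p')$ with $p,p'$ in the same block. Among them choose a basis $\chi(p_j)-\chi(p_j')$ of their span with maximal volume. It has at most $q$ elements. By Cramer's rule, each of the differences has coefficients in $[-1,1]$ in this basis.

Let $I_{t+1}$ be a block that is neither the first nor the last and contains none of the pairs $p_j,p_j'$. Fix $p_0\in I_{t+1}$. For each probability measure $\pi'$ on $I_{t+1}$,
$$\sum_p\pi'(p)\chi(p)=\chi(p_0)+\sum_j\kappa_j\big(\chi(p_j)-\chi(p_j')\big),$$
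where $\kappa_j\in[-1,1]$ depends affinely on $\pi'$. Define
$$\pi:=\frac1{4q+1}\Big(\pi'+\sum_j\big((1-\kappa_j)\delta_{p_j}+(1+\kappa_j)\delta_{p_j'}\big)+\mu\Big).$$
Here $\mu$ is the non-negative measure on the two endpoints of $I_t$ that brings the mass inside the parentheses to $2q$ on each side of $I_{t+1}$. It does not depend on $\pi'$, since each pair has mass $2$ and lies on one side. The $\kappa_j$ cancel in $\sum_p\pi(p)\chi(p)$. Therefore $\Lambda_{t+1}\pi':=\Lambda_t\pi$ has both properties.

The method returns the same point $x$ for all instances $\Lambda_m\pi$. One of the two points $p\in I_m$ satisfies $|x-p|\ge1/2$. For the instance $\Lambda_m\delta_p$, property 2 shows that $p$ also minimizes the part of the objective coming from outside $I_m$. Hence
$$f(x)-f^\star\ge\tfrac12(4q+1)^{-m},\qquad f^\star\le2(q+3)^m.$$
It follows that $4\epsilon\ge\big((4q+1)(q+3)\big)^{-m}$. ∎

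**Remark 1.** Theorem 5 concerns passes and is not a lower bound on the number of arithmetic operations. We also do not claim that the dependence on $k$ in Theorem 4 is optimal.

## Appendix A. Proof of Lemma 1

We begin with MFD. Each rule either appends $v$ to $Z$ or replaces $Z$ by $ZE+vc^T$, with a square matrix $E$ and a vector $c$. In rule 1, $E=L$ is invertible. In rule 3, $E$ consists of the first $\ell$ rows of $LQ$. If it were singular, the range of $LQ$ would contain $e_{\ell+1}$, contradicting (6).

We may therefore store $Z=YC$ with an invertible matrix $C$, together with the Gram matrix $Z^*Z$. Appending $v$ to $Z$ appends it to $Y$ and extends $C$ by a diagonal entry $1$. The other updates read
$$Y\leftarrow Y+v\,c^T(CE)^{-1},\qquad C\leftarrow CE.$$
All decisions and coefficients, including the vector $y$ constructed in the proof of Theorem 1, are determined by $Z^*Z$, $Z^*v$ and $\|v\|^2$. Each input thus requires:

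- the value $\|v\|^2$;
- $O(\ell)$ inner products of $v$ with columns of $Y$;
- $O(\ell)$ additions of a multiple of $v$ to a column of $Y$;
- $O(\ell^3)$ further operations.

Next we exploit sparsity. Let $m_i$ be the number of non-zero entries of $b_i$, and compute $XX^T$ once. Then $\tilde a_i$, $Xb_i$, $XR_i=XX^Ta_i-Xb_i$ and
$$\|R_i\|^2=a_i^TXX^Ta_i-2a_i^TXb_i+\|b_i\|^2$$
cost $O(k^2+km_i)$ operations. During a pass, we represent an element $V\in\mathcal E$ as $V=PX+S$, with $P\in\mathbb R^{k\times k}$ and $S\in\mathcal E$, and we also store $W:=VX^T$. Conversion to or from this form costs $O(k^2d)$. We have
$$\langle V,\tilde a_iR_i^T\rangle=\tilde a_i^T\big(Wa_i-P(Xb_i)-Sb_i\big).$$
Adding $\alpha\,\tilde a_iR_i^T$ to $V$ amounts to
$$P\leftarrow P+\alpha\,\tilde a_ia_i^T,\qquad S\leftarrow S-\alpha\,\tilde a_ib_i^T,\qquad W\leftarrow W+\alpha\,\tilde a_i(XR_i)^T.$$
Both operations cost $O(k^2+km_i)$.

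The first pass computes $\tau$, $g$ and $M$. In a refinement, the second pass applies $K$ to $Bg$ and to the columns of $U$, and the third feeds the multiples of the $v_i$ to MFD. Each pass spends $O(k^3+k^2m_i)$ operations on the index $i$. The at most $\ell+1$ other inputs of MFD are processed first, in explicit form. Together with the conversions and the remaining matrix products, they cost $O(k^3d)$. At any time we store $O(k)$ elements of $\mathcal E$ and $O(k)$ matrices of order $O(k)$. ∎
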